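\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathrm H}
\newcommand{\II}{\mathrm I}
\newcommand{\MM}{\mathrm M}
\newcommand{\dist}{\mathrm d}
\newcommand{\bZ}{\mathbf Z}

\title{An Inverse Theorem of Marton Type\\ for the Full Range of Additive Energies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Marton's conjecture, now a theorem, describes the sets $A\subseteq\F_2^n$ whose additive energy is close to the maximum $|A|^3$. We prove an inverse theorem that reaches down to the minimum $|A|^2$. If the energy is at least $|A|^{2+\eta}$, then some affine subspace of dimension $O_\varepsilon(\log|A|)$ contains at least $|A|^{\eta-\varepsilon}$ points of $A$. The exponent $\eta$ is optimal. The same subspaces control every $L^p$ norm of a function with spectrum in $A$. The main new tool is spatial coupling, taken from coding theory.
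\end{abstract}

\section{Introduction}

The additive energy $E(A)$ of a finite subset of an abelian group counts the solutions of $x_1+x_2=x_3+x_4$ in $A$. It lies between $|A|^2$ and $|A|^3$. Over $\F_2^n$, the obvious source of large energy is a subspace.

Marton conjectured that a set with $|A+A|\le K|A|$ is covered by $2K^C$ cosets of a subspace no larger than $A$. Gowers, Green, Manners, and Tao~\cite{ggmt} proved this with $C=12$. Liao~\cite{liao} reached $C=9$, and Song and Yue~\cite{sy} reached $C=5.287$. The Balog--Szemer\'edi--Gowers theorem~\cite{tv} transfers these results to sets of energy $|A|^3/K$. Both steps lose a power of $K$, so they give information only when $E(A)\ge|A|^{3-c}$ for a small constant $c$.

For sumsets, this restriction on the range was recently lifted. Cohen and Zakharov~\cite{cz} showed that if $|A+A|\le|A|^{2-\eta}$, then an affine subspace of dimension $O(\log|A|)$ contains $|A|^{\eta-\varepsilon}$ points of $A$. Park~\cite{park} found the correct order of the constant in the entropic form of their theorem. A small sumset forces large energy, but the converse fails. For example, a union of $N^{1/4}$ independent subspaces of size $N^{3/4}$ has energy of order $N^{5/2}$ and a sumset of order $N^2$.

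This leaves the following question.
\begin{center}
\emph{Is every polynomial excess of additive energy caused by a subspace?}
\end{center}
We show that it is.

\subsection{Our Results}

For nonempty $A\subseteq\F_2^n$ and $C>0$, define
\[
\MM_C(A):=\max\{|A\cap(x+V)|:\ x\in\F_2^n,\ V\le\F_2^n,\ |V|\le|A|^C\}.
\]

\begin{theorem}[Inverse theorem for energy, special case of Theorem~\ref{thm:formal}]\label{thm:energy}
For every $\varepsilon>0$ there is $C$ such that every nonempty $A\subseteq\F_2^n$ satisfies
\[
E(A)\le|A|^{2+\varepsilon}\,\MM_C(A).
\]
\end{theorem}

The bound is sharp up to the factor $|A|^\varepsilon$. Indeed, take $A=V+\{e_1,\dots,e_s\}$ with the $e_i$ independent modulo $V$. Then $E(A)\ge|A|^2|V|$ and $\MM_C(A)\le|V|(1+C\log|A|)$. Since $E(A)\ge|A|^4/|A+A|$, the theorem also contains the sumset statement of Cohen and Zakharov quoted above.

The proof gives a Fourier restriction estimate for every exponent.

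\begin{theorem}[Restriction estimate, informal version of Theorem~\ref{thm:formal}]\label{thm:restriction}
For $p\ge2$ and $\varepsilon>0$ there is $C$ such that every $f$ supported on $A\subseteq\F_2^n$ satisfies
\[
\|\widehat f\|_p\le|A|^{\varepsilon}\,\MM_C(A)^{1/2-1/p}\,\|f\|_2 .
\]
\end{theorem}

In particular, for $q\ge3$ the equation $x_1+\dots+x_q=0$ has at most $|A|^{q/2+\varepsilon}\MM_C(A)^{q/2-1}$ solutions in $A$, with $C=C(q,\varepsilon)$. Corollary~\ref{cor:char} gives a converse. Up to factors $|A|^{o(1)}$, a set is a $\Lambda(p)$ set for all $p$ exactly when it meets every affine subspace of logarithmic dimension in few points.

The main step works in every abelian group. Write $\dim B$ for the size of the largest dissociated subset of $B$.

\begin{theorem}[General groups, informal version of Theorem~\ref{thm:general}]
Fix $\eta>0$. In any abelian group, a finite set with $E(A)\ge|A|^{2+\eta}$ has a subset $B$ with $|B|\ge|A|^{\eta-o(1)}$ and $\dim B\le|A|^{o(1)}$.
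\end{theorem}

For comparison, Shkredov and Yekhanin~\cite{shy} obtain a subset of dimension $O(K\log|A|)$ from energy $|A|^3/K$. Here that bound is $O(|A|^{1-\eta}\log|A|)$.

Our results extend the range of Marton's theorem. They do not determine its optimal covering exponent. We also do not know whether the factor $|A|^\varepsilon$ in Theorem~\ref{thm:energy} can be replaced by a constant.

\section{Technique Overview}

Section~\ref{sec:o1} recalls the part of~\cite{ggmt} that we use. Section~\ref{sec:o2} describes the argument for sumsets. Section~\ref{sec:o3} outlines our proof.

\subsection{Summary of GGMT25}\label{sec:o1}

Take four copies $Z_1,\dots,Z_4$ of a random variable, and condition on their sum. In characteristic two, the variables $Z_1+Z_2$, $Z_1+Z_3$, and $Z_2+Z_3$ add to zero. If they are almost pairwise independent, the entropic Balog--Szemer\'edi--Gowers lemma produces a law of small doubling. We use this endgame, and we use the entropic form of Marton's theorem as a black box.

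\subsection{Summary of Cohen--Zakharov and Park}\label{sec:o2}

Suppose no subspace of moderate dimension carries much of the entropy of $X$. These authors show that adding an \emph{independent} copy then nearly doubles the entropy. In Park's version~\cite{park}, the endgame forces the relative entropy defect to increase when $X$ is replaced by a sum or by a posterior. This can happen only boundedly often.

Independence is the obstacle to an energy version. When $E(A)=|A|^{2+\eta}$, two entries of a typical additive quadruple may share a constant fraction of their entropy. This dependence can be much larger than the excess $\eta\log|A|$.

\subsection{Summary of Our Proof}\label{sec:o3}

\paragraph{An extremal relation.}
We first maximize a restriction ratio. This gives a random solution of $X_1+X_2=X_3+X_4$ in which every entry has the same law $X$, and which satisfies
\[
\II[X_1,\dots,X_4:W]\ge\frac{1+\varepsilon}2\sum_{s=1}^4\II[X_s:W]\qquad\text{for every }W.
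\]
Trivial solutions already give the coefficient $1/2$. The excess energy is recorded in $\varepsilon$.

\paragraph{Splitting by spatial coupling.}
Replace $X$ by a signed sum of three copies of itself, and repeat to form a tree. Kothari and Manohar~\cite{km} use related chains of substitutions for locally correctable codes. We want to divide the leaves into two groups whose sums $Z$ and $Z'$ are \emph{both} nearly independent of $X=Z+Z'$.

To do so, we give each vertex a position on a line, with the children at random nearby positions. Leaves that exit on the right go to $Z$, and leaves that exit on the left go to $Z'$. The information that either side has about a vertex obeys the recursion of a spatially coupled code. The displayed inequality says that all parts of this code have rate above $1/2$. We deduce that neither side knows much about the root.

This is an instance of threshold saturation, discovered by Kudekar, Richardson, and Urbanke~\cite{kru}. Our shift argument adapts the potential method of~\cite{yjnp,kymp} to arbitrary channels. It makes the leaked information a fraction $\delta$ of $\HH[X]$ with only $\delta^{-O(1)}$ leaves.

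\paragraph{From the splitting to a subspace.}
The splitting yields many weakly dependent copies of $X$ whose sums have small entropy. We then prove a version of the Cohen--Zakharov--Park theorem that tolerates weak dependence. Our subspaces are functions of other copies in the same exchangeable sequence, so the dependence never accumulates. This step loses an arbitrarily small power of the number of leaves. The polynomial bound on that number makes the loss affordable.

\section{Preliminaries}

Section~\ref{sec:p1} sets the notation. Section~\ref{sec:p2} records the results taken from~\cite{ggmt}. Section~\ref{sec:p3} introduces channels.

\subsection{Notation}\label{sec:p1}

Logarithms are binary, and random variables take finitely many values. We write $\Gamma$ for a discrete abelian group and $G$ for $\F_2^n$. For finitely supported $f$ on $\Gamma$, set $\widehat f(\xi):=\sum_xf(x)\xi(x)$ for each character $\xi$. Norms of $f$ use counting measure, and norms of $\widehat f$ use Haar probability measure. Thus $E(A)=\|\widehat{1_A}\|_4^4$.

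For $V\le G$, let $\pi_V$ be the quotient map and let $\mathrm U_V$ be uniform on $V$. When $V$ is a function of $W$, the entropy $\HH[\pi_VX\mid W]$ is averaged over $W$ as usual. We use two consequences of the chain rule without comment:
\[
\HH[X\mid Y]\le\HH[X\mid Y,W]+\II[X,Y:W],\qquad
\II[X:X'\mid Y,Y']\le\II[X,Y:X',Y'].
\]

\subsection{Entropic inverse theorems}\label{sec:p2}

For laws on $G$, set $\dist[X;Y]:=\HH[X'+Y']-\frac12\HH[X]-\frac12\HH[Y]$, where $X',Y'$ are independent copies.

\begin{lemma}[Entropic Marton theorem]\label{lem:pfr}
Suppose $X$ takes values in $G$. Then some $V\le G$ satisfies
\[
\HH[\pi_VX]\le11\dist[X;X],\qquad \dim V\le\HH[X]+11\dist[X;X].
\]
\end{lemma}
\begin{proof}
Theorem~1.8 of~\cite{ggmt} gives $V$ with $2\dist[X;\mathrm U_V]\le11\dist[X;X]$. The left side equals $2\HH[\pi_VX]+\dim V-\HH[X]$. Both claims follow because $\HH[\pi_VX]\ge0$ and $\HH[X]\le\HH[\pi_VX]+\dim V$.
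\end{proof}

\begin{lemma}[{Entropic Balog--Szemer\'edi--Gowers, \cite[Lemma~A.2]{ggmt}}]\label{lem:bsg}
Suppose $U,U'$ are jointly distributed in $G$, and set $T:=U+U'$. Then
\[
\E_{t\sim T}\,\dist[(U\mid T=t);(U'\mid T=t)]\le3\II[U:U']+2\HH[T]-\HH[U]-\HH[U'].
\]
\end{lemma}

\subsection{Channels}\label{sec:p3}

Channels describe partial observations of a fixed random variable $X$.

\begin{definition}[Channel]
A channel $P$ is a randomized map from the support of $X$ to a finite set. Separate uses of channels have independent randomness. Write $P\preceq Q$ if the output of $P$ can be simulated from the output of $Q$ alone. Let $\mathbf0$ be the constant channel and $\mathbf1$ the identity. Define
\[
a(P):=\II[X:P(X)],\qquad b(P,Q):=\II[X:P(X),Q(X)].
\]
\end{definition}

Both quantities are monotone under $\preceq$, and $a(P)\le b(P,P)\le\HH[X]$. Improving one observation helps less when the other observation is better.

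\begin{lemma}[Diminishing returns]\label{lem:dim}
Suppose $P\preceq Q$ and $R\preceq R'$. Then
\[
0\le\big(b(R,Q)-b(R,P)\big)-\big(b(R',Q)-b(R',P)\big)\le a(R')-a(R).
\]
In particular, $b(R',Q)-b(R',P)\le a(Q)-a(P)$.
\end{lemma}
\begin{proof}
Realize the outputs as a Markov chain $P-Q-X-R'-R$. The middle expression is
\[
\II[X:Q\mid P,R]-\II[X:Q\mid P,R,R']=\II[Q:R'\mid P,R],
\]
because $(P,Q)$ and $(R,R')$ are independent given $X$. The same independence gives
\[
\II[Q:R'\mid P,R]\le\II[X:R'\mid P,R]\le\II[X:R'\mid R]=a(R')-a(R).
\]
For the last claim, take $R=\mathbf0$.
\end{proof}

\section{Proof of the Inverse Theorem}

Section~\ref{sec:ext} constructs the extremal relation, and Section~\ref{sec:split} splits its marginal. These two parts hold in any abelian group. Section~\ref{sec:pool} builds the weakly dependent copies. Section~\ref{sec:growth} extracts a subspace from them. Section~\ref{sec:end} proves the main theorem.

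\subsection{Extremal relations}\label{sec:ext}

Fix an integer $k\ge2$ and $\varepsilon\in(0,1]$. Call a tuple in $\Gamma^{2k}$ \emph{balanced} if its first $k$ entries and its last $k$ entries have the same sum.

\begin{definition}[Irreducible relation]
A random balanced tuple $\mathbf X=(X_1,\dots,X_{2k})$ is $\varepsilon$-irreducible if its law is invariant under a transitive group of coordinate permutations and every jointly distributed $W$ satisfies
\begin{equation}\label{eq:irr}
\II[\mathbf X:W]\ge\frac{1+\varepsilon}2\sum_{s=1}^{2k}\II[X_s:W].
\end{equation}
We write $X$ for the common law of its entries and set $h:=\HH[X]$.
\end{definition}

The duality between norm inequalities and entropy inequalities~\cite{cce} supplies such a tuple.

\begin{lemma}[Extremal relation]\label{lem:ext}
Suppose $A\subseteq\Gamma$ is finite and nonempty. There is an $\varepsilon$-irreducible tuple with entries in $A$ such that every $f$ supported on $A$ satisfies
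\[
\|\widehat f\|_{2k}\le|A|^{\varepsilon/2}\,2^{(\frac12-\frac1{2k})h}\,\|f\|_2 .
\]
\end{lemma}
\begin{proof}
Set $r:=2/(1+\varepsilon)$. Let $\Lambda$ be the maximum of $\|\widehat f\|_{2k}$ over $f$ supported on $A$ with $\|f\|_r=1$. Expanding the norm as a sum over balanced tuples shows that the maximum is attained at some $f_0\ge0$.

Take any random balanced tuple $\mathbf Y$ in $A^{2k}$, with marginal mass functions $p_s$. We have
\begin{equation}\label{eq:dual}
\HH[\mathbf Y]-\frac1r\sum_s\HH[Y_s]\le\log\sum_{\mathbf y\text{ balanced}}\prod_sp_s(y_s)^{1/r}\le2k\log\Lambda .
\end{equation}
The first step is Jensen's inequality. The second step writes the sum as an integral of $2k$ Fourier transforms, applies H\"older's inequality, and uses $\|p_s^{1/r}\|_r=1$.

Give $\mathbf X$ the law $\Lambda^{-2k}\prod_sf_0(x_s)$ on balanced tuples. This law is invariant under permutations of each half and under exchange of the halves. Since $f_0^r$ is a probability mass function, $-\E\log f_0(X_s)\ge h/r$. Hence $\HH[\mathbf X]\ge2k\log\Lambda+2kh/r$, and $\mathbf X$ attains equality in Eq.~\eqref{eq:dual}. Apply Eq.~\eqref{eq:dual} to each conditional law of $\mathbf X$ given $W$, average, and subtract. This gives Eq.~\eqref{eq:irr}.

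Finally, $\HH[\mathbf X]\le(2k-1)h$, so $2k\log\Lambda\le(k-1)h$. The result follows from $\|f\|_r\le|A|^{\varepsilon/2}\|f\|_2$.
\end{proof}

\subsection{Splitting by spatial coupling}\label{sec:split}

Fix an $\varepsilon$-irreducible tuple $\mathbf X$. For a channel $P$, define
\[
J(P):=\II[\mathbf X:P(X_1),\dots,P(X_{2k})].
\]
Let $F(P)$ be the following channel. On input $x$, it samples $\mathbf X$ conditioned on $X_{2k}=x$ and outputs $(P(X_s))_{s<2k}$. Note that $P\preceq Q$ implies $F(P)\preceq F(Q)$.

The chain rule bounds the increments of $J$ from above. Irreducibility bounds $J$ from below.

\begin{lemma}[Two bounds for one relation]\label{lem:one}
Suppose $P\preceq Q$ and $R\preceq F(P)$. Then
\[
J(Q)-J(P)\le2k\big(b(R,Q)-b(R,P)\big),\qquad J(P)\ge k(1+\varepsilon)\,b(P,F(P)).
\]
\end{lemma}
\begin{proof}
Change the channel from $P$ to $Q$ one coordinate at a time. When coordinate $s$ is changed, the outputs at the other coordinates form a channel $R_s$ with input $X_s$. By the chain rule, the information about $\mathbf X$ increases by $b(R_s,Q)-b(R_s,P)$. Every other coordinate is observed through $P$ or $Q$, so transitivity gives $R_s\succeq F(P)\succeq R$. Lemma~\ref{lem:dim} now gives the first bound.

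For the second bound, apply Eq.~\eqref{eq:irr} with $W:=(P(X_s))_{s\le2k}$. By transitivity, each $\II[X_s:W]$ equals $b(P,F(P))$.
\end{proof}

We now run this operation along a line, with opposite boundary conditions at the two ends.

\begin{definition}[Coupled channels]\label{def:coupled}
Set $w:=\lceil2/\varepsilon\rceil$, and fix an integer $L\ge1$. For $i\in\mathbb Z$ and $t\ge0$, define
\[
P_i^t:=\begin{cases}
\mathbf0&\text{if }i\le-L,\\
\mathbf1&\text{if }i\ge L,\text{ or if }|i|<L\text{ and }t=0,\\
F(\overline P_i^{\,t-1})&\text{if }|i|<L\text{ and }t\ge1.
\end{cases}
\]
Here $\overline P_i^{\,t}$ chooses a uniform offset $\xi\in\{-w,\dots,w\}$ and outputs $\xi$ together with the output of $P_{i+\xi}^t$. Write $a_i^t:=a(P_i^t)$ and $b_i^t:=b(P_i^t,P_i^t)$.
\end{definition}

Induction on $t$ gives
\begin{equation}\label{eq:mono}
P_i^{t+1}\preceq P_i^t\preceq P_{i+1}^t,\qquad P^t_{i-w}\preceq\overline P_i^{\,t}\preceq\overline P_{i+1}^{\,t}.
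\end{equation}
The next lemma shows that the information at the center decays exponentially.

\begin{lemma}[Threshold saturation]\label{lem:sat}
There are $\rho,\sigma\in(0,1)$ and $C_1\ge1$, depending only on $\varepsilon$, such that
\[
a_0^t\le C_1\big((1-\sigma)^t\rho^{-L}+\rho^L\big)h\qquad\text{for all }L\ge1\text{ and }t\ge0.
\]
\end{lemma}
\begin{proof}
Fix $t$. Write $P_i,\overline P_i$ for the channels at time $t$, and set $d_i:=a_i^t-a_i^{t+1}\ge0$. Suppose $i<L$, so that $P_i^{t+1}\preceq F(\overline P_i)$. We have
\begin{align*}
\frac{J(\overline P_{i+1})-J(\overline P_i)}{2k}
&\le b(P_i^{t+1},\overline P_{i+1})-b(P_i^{t+1},\overline P_i)\\
&\le b(P_i,\overline P_{i+1})-b(P_i,\overline P_i)+d_i\\
&=\frac{b(P_i,P_{i+w+1})-b(P_i,P_{i-w})}{2w+1}+d_i .
\end{align*}
The first step is Lemma~\ref{lem:one}. The second step is the upper bound in Lemma~\ref{lem:dim}. The last step holds because $b(P_i,\overline P_l)$ is the average of $b(P_i,P_{l+\xi})$ over $\xi$.

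Fix $m<L$ and sum over $i<m$. All terms vanish when $i$ is sufficiently negative. We have
\begin{align*}
&\sum_{i<m}\big(b(P_i,P_{i+w+1})-b(P_i,P_{i-w})\big)\\
&\quad=\sum_{i<m-w}\big(b(P_i,P_{i+w+1})-b(P_i,P_{i+w})\big)+\sum_{i=m-w}^{m-1}b(P_i,P_{i+w+1})\\
&\quad\le a_m^t+w\,b_{m+w}^t\\
&\quad\le(w+1)\,b_{m+w}^t .
\end{align*}
The first step shifts the index in the subtracted terms and uses the symmetry of $b$. The second step bounds each difference by $a^t_{i+w+1}-a^t_{i+w}$, using Lemma~\ref{lem:dim}, and telescopes. It bounds the remaining $w$ terms by Eq.~\eqref{eq:mono}. The last step also uses Eq.~\eqref{eq:mono}.

Both $\overline P_m$ and $F(\overline P_m)$ dominate $P^{t+1}_{m-w}$. Hence Lemma~\ref{lem:one} gives $J(\overline P_m)\ge k(1+\varepsilon)b_{m-w}^{t+1}$. Since $(2w+2)/(2w+1)\le1+\varepsilon/4$, we conclude that
\begin{equation}\label{eq:front}
(1+\varepsilon)\,b_{m-w}^{t+1}\le\Big(1+\frac\varepsilon4\Big)b_{m+w}^t+2\sum_{i<m}d_i+2h\,1_{m\ge L}.
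\end{equation}
For $m\ge L$ the last term makes this trivial, so it holds for every integer $m$.

Define $\rho\in(0,1)$ by $\rho^{2w}=(1+\varepsilon/2)/(1+\varepsilon)$. Set
\[
\mathcal A_t:=\sum_i\rho^ia_i^t,\qquad\mathcal B_t:=\sum_i\rho^ib_i^t .
\]
These sums converge because the terms with $i\le-L$ vanish. Multiply Eq.~\eqref{eq:front} by $\rho^m$, sum over $m$, and divide by $(1+\varepsilon)\rho^w$. This gives
\[
\mathcal B_{t+1}\le\theta\mathcal B_t+\kappa(\mathcal A_t-\mathcal A_{t+1})+\kappa\rho^Lh,
\]
where
\[
\theta:=\frac{1+\varepsilon/4}{1+\varepsilon/2}<1,\qquad\kappa:=\frac2{(1-\rho)(1+\varepsilon)\rho^w}.
\]
Set $\Psi_t:=\mathcal B_t+\kappa\mathcal A_t$ and $\sigma:=(1-\theta)/(1+\kappa)$. Since $\mathcal A_t\le\mathcal B_t$, we obtain
\[
\Psi_{t+1}\le(1-\sigma)\Psi_t+\kappa\rho^Lh .
\]
Also $\Psi_0\le(1+\kappa)\rho^{-L}h/(1-\rho)$ and $a_0^t\le\Psi_t$. Iterating proves the lemma.
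\end{proof}

The same bound applies to the left and right ends of the line. This gives the splitting.

\begin{lemma}[Splitting]\label{lem:split}
There is $\beta=\beta(k,\varepsilon)\ge1$ with the following property. For every $\delta\in(0,1/2]$, we can write $X=Z+Z'$ with
\[
\II[X:Z]+\II[X:Z']\le\delta h .
\]
Each of $Z,Z'$ is a sum, with fixed signs, of at most $\delta^{-\beta}$ variables having the law of $X$.
\end{lemma}
\begin{proof}
Define a random procedure $\mathrm{Split}(x,i,t)$ that returns a pair with sum $x$.
\begin{enumerate}
\item If $i\le-L$, return $(0,x)$.
\item Otherwise, if $i\ge L$ or $t=0$, return $(x,0)$.
\item Otherwise, sample $\mathbf X$ conditioned on $X_{2k}=x$, and sample independent uniform offsets $\xi_s\in\{-w,\dots,w\}$. Run $\mathrm{Split}(X_s,i+\xi_s,t-1)$ independently for $s<2k$. Return the sum of the results for $s\le k$ minus the sum of the results for $k<s<2k$.
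\end{enumerate}
Sample the offsets in advance on the full $(2k-1)$-ary tree of depth $t$. Call this array $\Xi$. It is independent of the input. Write $(Z,Z')$ for the returned pair.

By induction on $t$, the channel $x\mapsto(\Xi,Z)$ can be simulated from $P_i^t$. Indeed, the output of $P_i^t$ in the third case contains the offsets $\xi_s$ and the outputs of $P^{t-1}_{i+\xi_s}$ on the $X_s$. The offsets are symmetric, so the same induction shows that $x\mapsto(\Xi,Z')$ can be simulated from $P_{-i}^t$.

Now run $\mathrm{Split}(X,0,t)$. We obtain
\[
\II[X:Z\mid\Xi]+\II[X:Z'\mid\Xi]\le2a_0^t .
\]
By Lemma~\ref{lem:sat}, we can choose $L$ and then $t$, both $O_\varepsilon(\log(1/\delta))$, so that $2a_0^t\le\delta h$. Fix a value of $\Xi$ for which the sum of the two informations is at most its average. This fixes the shape of the tree and the assignment of the leaves. Every leaf has the law of $X$, and there are at most $(2k-1)^t\le\delta^{-\beta}$ leaves.
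\end{proof}

\subsection{Weakly dependent copies and stable frames}\label{sec:pool}

From now on the group is $G=\F_2^n$. In this section and the next, $\beta\ge1$ is fixed, $\delta$ is sufficiently small in terms of $\beta$, and $h:=\HH[X]>0$. We assume that
\begin{equation}\label{eq:hyp}
X=Z+Z',\qquad\II[X:Z]+\II[X:Z']\le\delta h,\qquad\HH[Z],\HH[Z']\le\delta^{-\beta}h .
\end{equation}
Implied constants depend only on $\beta$. Walking back and forth between $Z$ and $Z'$ produces the required copies.

\begin{lemma}[Weakly dependent copies]\label{lem:pool}
Set $N:=\lceil\delta^{-\beta-1}\rceil$. There is an exchangeable sequence $x_1,\dots,x_N$, each with the law of $X$, such that
\begin{align}
\II[x_I:x_{I'}]&\le2\delta h|I|&&\text{for disjoint index sets }I,I',\label{eq:weak}\\
\HH[x_1+\dots+x_j]&\le6\delta^{-\beta}h&&\text{for }j\le N.\label{eq:small}
\end{align}
\end{lemma}
\begin{proof}
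Form a Markov chain $z_0,\dots,z_{2N}$ in which $(z_{l-1},z_l)$ has the law of $(Z,Z')$ for odd $l$ and of $(Z',Z)$ for even $l$. Set $x_l:=z_{l-1}+z_l$. Then $\II[x_l:x_{<l}]\le\II[x_l:z_{l-1}]\le\delta h$. Consequently,
\[
\tau:=2Nh-\HH[x_1,\dots,x_{2N}]\le2N\delta h .
\]
The sum of all the $x_l$ is $z_0+z_{2N}$, whose entropy is at most $2\delta^{-\beta}h$.

Permute the $x_l$ uniformly at random. This makes them exchangeable and preserves their sum. By concavity of entropy, it does not increase $\tau$. The quantities $\II[x_l:x_{<l}]$ are now nondecreasing in $l$, and they add to $\tau$. Hence they are at most $2\delta h$ for $l\le N$. The chain rule and exchangeability give Eq.~\eqref{eq:weak}.

Conditioning on $x_{>j}$ shows that
\[
\HH[x_1+\dots+x_{2N}]\ge\HH[x_1+\dots+x_j]-\II[x_{\le j}:x_{>j}]\ge\HH[x_1+\dots+x_j]-\tau .
\]
Since $\tau\le4\delta^{-\beta}h$, Eq.~\eqref{eq:small} follows. Keep only the first $N$ variables.
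\end{proof}

We let some copies determine a subspace, and we test that subspace on fresh copies.

\begin{definition}[Frames]
Set
\[
K:=\lceil528(\beta+1)\rceil,\qquad S:=\lfloor(\beta+\tfrac12)\log(1/\delta)\rfloor,\qquad B:=2^{K+S+2}.
\]
A frame is a pair $(i,V)$, where the subspace $V\le G$ is a function of $x_{\le i}$. Define
\[
e_j(i,V):=\HH[\pi_V(x_{i+1}+\dots+x_{i+j})\mid x_{\le i}].
\]
A frame $(i',V')$ is a small refinement of $(i,V)$ if $i\le i'\le i+B$, $V\subseteq V'$, and $\E\dim(V'/V)\le9Bh$.
\end{definition}

By exchangeability, a refinement cannot increase any $e_j$. Repeated refinement therefore reaches a stable frame.

\begin{lemma}[Stable frame]\label{lem:stable}
There is a frame $(i,V)$ with $i+2B\le N$ and $\E\dim V\le9Nh$ such that every small refinement satisfies
\begin{equation}\label{eq:stable}
e_j(i,V)-e_j(i',V')\le\delta^{1/4}hj\qquad\text{for }j=1,2,4,\dots,2^{K+S}.
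\end{equation}
\end{lemma}
\begin{proof}
Start from $(0,\{0\})$. While some small refinement violates Eq.~\eqref{eq:stable}, pass to it. The sum of $e_j/j$ over the listed $j$ is initially at most $(K+S+1)h$, and each step lowers it by more than $\delta^{1/4}h$. Thus there are at most $s_0:=(K+S+1)\delta^{-1/4}$ steps. For small $\delta$,
\[
(s_0+2)B=O\big(\delta^{-\beta-3/4}\log(1/\delta)\big)\le N .
\]
So enough copies are available throughout, and the final frame has $\E\dim V\le9s_0Bh\le9Nh$.
\end{proof}

\subsection{Entropy growth in a stable frame}\label{sec:growth}

Fix the frame from Lemma~\ref{lem:stable}. Write $W:=x_{\le i}$ and $e_j:=e_j(i,V)$. Fix a power of two $j\le2^S$, and set $\Delta:=\delta^{1/4}hj$. Cut the copies after $x_i$ into consecutive blocks of length $j$. Let $Y_1,Y_2,\dots$ be the block sums in $G/V$.

Until the end of the proof of Lemma~\ref{lem:double}, all entropies and informations are conditioned on $W$. The $Y_l$ are exchangeable given $W$. By Eq.~\eqref{eq:weak}, two disjoint families of $O(1)$ blocks have mutual information $O(\Delta)$.

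\begin{definition}[States]
The state of depth zero is $(Y_1,\varnothing)$. A state $\bZ=(Z,\Lambda)$ of depth $d$ consists of a variable $Z$ and a tuple $\Lambda$ of variables, all linear forms in $2^d$ blocks. Let $(Z_s,\Lambda_s)$ be its copy on the $s$th group of $2^d$ blocks. The two states of depth $d+1$ derived from it are
\[
\bZ^+:=\big(Z_1+Z_2,(\Lambda_1,\Lambda_2)\big),\qquad
\bZ^-:=\big(Z_1,(\Lambda_1,\Lambda_2,Z_1+Z_2)\big).
\]
Write $\HH(\bZ):=\HH[Z\mid\Lambda]$. Superscripts are applied from left to right.
\end{definition}

The variable $Z$ of a state of depth $d$ is a sum of $2^u$ distinct blocks for some $u\le d$. By the chain rule, $\HH(\bZ^+)+\HH(\bZ^-)=\HH[Z_1,Z_2\mid\Lambda_1,\Lambda_2]$. Hence, for depth at most $K$,
\begin{equation}\label{eq:cons}
2\HH(\bZ)-O(\Delta)\le\HH(\bZ^+)+\HH(\bZ^-)\le2\HH(\bZ),\qquad\HH(\bZ^-)\le\HH(\bZ).
\end{equation}
The next lemma is the only place where we use Marton's theorem.

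\begin{lemma}[Endgame]\label{lem:endgame}
Suppose $\bZ$ has depth $d<K$. Then
\[
2\HH(\bZ^-)\le\HH(\bZ^{+-})+\frac{32}{33}\HH(\bZ^{--})+O(\Delta).
\]
\end{lemma}
\begin{proof}
We use six copies of $\bZ$, which occupy at most $B$ of the variables $x_l$. Set
\[
T:=Z_1+Z_2,\quad U:=Z_1+Z_3,\quad\Sigma:=(Z_1+Z_2+Z_3+Z_4,\Lambda_1,\dots,\Lambda_4),\quad I:=\II[T:U\mid\Sigma].
\]
By exchangeability, $T$, $U$, and $T+U=Z_2+Z_3$ have the same entropy given $\Sigma$. Each pair of them has mutual information $I$ given $\Sigma$. The definitions give $\HH(\bZ^{+-})=\HH[T\mid\Sigma]$ and $\HH(\bZ^{-+})=\HH[U\mid T,\Sigma]$. Thus
\begin{equation}\label{eq:comm}
\HH(\bZ^{+-})=\HH(\bZ^{-+})+I .
\end{equation}

For $s=1,2,3$, let $\Omega_s:=(\Lambda_{2s-1},\Lambda_{2s},Z_{2s-1}+Z_{2s})$. Then $(Z_1,\Omega_1)$, $(Z_3,\Omega_2)$, and $(Z_5,\Omega_3)$ are copies of $\bZ^-$. The pair $\Omega:=(\Omega_1,\Omega_2)$ carries the same information as $(T,\Sigma)$.

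Apply Lemma~\ref{lem:bsg} to $U$ and $T+U$ at each value of $(W,\Sigma)$, and average. Once $T$ is fixed, the laws of these two variables are translates. Therefore the law of $U$ given $(W,\Omega)$ has average self-distance at most $3I$. Lemma~\ref{lem:pfr} then gives a subspace $V'\supseteq V$, depending on $(W,\Omega)$, such that
\[
\HH[\pi U\mid\Omega]\le33I,\qquad\E\dim(V'/V)\le\HH[U\mid\Omega]+33I\le33\HH[U]\le33\cdot2^{d+1}jh\le9Bh .
\]
Here $\pi:G/V\to G/V'$ is the quotient map.

We show that $V'$ captures the first copy of $\bZ^-$ and misses the third. For the first copy, we have
\begin{equation}\label{eq:captured}
\HH[\pi Z_1\mid\Omega]\le\HH[\pi Z_1\mid Z_3,\Omega]+\II[Z_1:Z_3\mid\Omega]\le33I+O(\Delta).
\end{equation}
The first step adds $Z_3$ to the conditioning. The second step uses $U=Z_1+Z_3$ and the fact that $(Z_1,\Omega_1)$ and $(Z_3,\Omega_2)$ use disjoint blocks.

For the third copy, set $i':=i+4\cdot2^dj$. Then $(i',V')$ is a small refinement of $(i,V)$, and $\Omega$ is a function of $x_{\le i'}$. The variable $Z_5$ is the image of a sum of $j'$ copies with indices above $i'$, where $j'\le2^dj$ is a power of two. We have
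\begin{equation}\label{eq:missed}
\HH[Z_5\mid\pi Z_5,\Omega]=\HH[Z_5\mid\Omega]-\HH[\pi Z_5\mid\Omega]\le e_{j'}(i,V)-e_{j'}(i',V')=O(\Delta).
\end{equation}
The first step is the chain rule. The second step drops $\Omega$ from the first entropy and conditions the second entropy on all of $x_{\le i'}$. The last step is Eq.~\eqref{eq:stable}.

Combining the two estimates, we have
\begin{align*}
\HH(\bZ^{--})&=\HH[Z_5\mid Z_1+Z_5,\Omega_1,\Omega_3]\\
&\le\HH[Z_5\mid Z_1+Z_5,\Omega,\Omega_3]+O(\Delta)\\
&\le\HH[\pi Z_1\mid\Omega]+\HH[Z_5\mid\pi Z_5,\Omega]+O(\Delta)\\
&\le33I+O(\Delta).
\end{align*}
The first step uses the definition and exchangeability. The second step adds $\Omega_2$, whose blocks are disjoint from those of all the other variables. The third step holds because $\pi Z_1$ and $Z_1+Z_5$ determine $\pi Z_5$. The last step uses Eqs.~\eqref{eq:captured} and~\eqref{eq:missed}.

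Finally, Eq.~\eqref{eq:cons} for $\bZ^-$ and Eq.~\eqref{eq:comm} give
\[
2\HH(\bZ^-)\le\HH(\bZ^{+-})-I+\HH(\bZ^{--})+O(\Delta).
\]
Substitute $I\ge\HH(\bZ^{--})/33-O(\Delta)$.
\end{proof}

As in~\cite{park}, this inequality drives the relative entropy defect to zero.

\begin{lemma}[Near doubling]\label{lem:double}
Set $r:=66/(66+K)$. Then $e_{2j}\ge(2-r)e_j-O(\Delta)$.
\end{lemma}
\begin{proof}
Set $r_u:=66/(66+u)$. We prove by induction on $u\le K$ that
\[
\HH(\bZ^-)\le r_u\HH(\bZ)+O(\Delta)
\]
for every state of depth at most $K-u$. The case $u=0$ is in Eq.~\eqref{eq:cons}. If $\bZ$ has depth at most $K-u-1$, we have
\begin{align*}
2\HH(\bZ^-)&\le r_u\HH(\bZ^+)+\tfrac{32}{33}r_u\HH(\bZ^-)+O(\Delta)\\
&\le2r_u\HH(\bZ)-\tfrac1{33}r_u\HH(\bZ^-)+O(\Delta).
\end{align*}
The first step uses Lemma~\ref{lem:endgame} and the induction hypothesis for $\bZ^+$ and $\bZ^-$. The second step uses Eq.~\eqref{eq:cons}. Since $r_u/(1+r_u/66)=r_{u+1}$, the induction is complete. The implied constant changes only $K$ times.

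Apply the case $u=K$ to the state of depth zero, and use the lower bound in Eq.~\eqref{eq:cons}.
\end{proof}

Large sums have small entropy by Eq.~\eqref{eq:small}. Near doubling then forces $e_1$ to be small.

\begin{lemma}[From a splitting to a subspace]\label{lem:subspace}
For every $\beta\ge1$ and $\alpha>0$ there are $\delta\in(0,1/2]$ and $C_2$ with the following property. Suppose Eq.~\eqref{eq:hyp} holds. Then there are a variable $W$, jointly distributed with $X$, and a subspace $V$ depending on $W$ such that
\[
\E\dim V\le C_2h,\qquad\HH[X\mid\pi_VX,W]\ge(1-\alpha)h .
\]
\end{lemma}
\begin{proof}
Use the stable frame, and realize $X$ as $x_{i+1}$. Lemma~\ref{lem:double} gives
\[
\frac{e_{2j}}{2j}\ge2^{-r}\,\frac{e_j}j-O(\delta^{1/4}h),
\]
because $1-r/2\ge2^{-r}$ for $r\in[0,1]$. We have
\[
e_1\le2^{rS}\Big(\frac{e_{2^S}}{2^S}+O(S\delta^{1/4}h)\Big)\le\delta^{-1/8}\Big(12\delta^{1/2}h+O(S\delta^{1/4}h)\Big)=O\big(\delta^{1/8}\log(1/\delta)\,h\big).
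\]
The first step iterates the preceding inequality $S$ times. The second step uses $r\le1/(8(\beta+1))$, the definition of $S$, and Eq.~\eqref{eq:small}. The last step uses $S=O(\log(1/\delta))$.

By the chain rule, $\HH[X\mid\pi_VX,W]=h-\II[X:W]-e_1$. Eq.~\eqref{eq:weak} gives $\II[X:W]\le2\delta h$. Choose $\delta$ small enough that $2\delta h+e_1\le\alpha h$, and take $C_2:=9N$.
\end{proof}

\subsection{The restriction estimate and its consequences}\label{sec:end}

We now apply the splitting and the subspace lemma to the extremal relation.

\begin{theorem}[Main theorem, formal version of Theorems~\ref{thm:energy} and~\ref{thm:restriction}]\label{thm:formal}
Suppose $2\le p<\infty$ and $\varepsilon\in(0,1]$. There is $C=C(p,\varepsilon)$ such that, for every $n$, every nonempty $A\subseteq\F_2^n$, and every complex function $f$ supported on $A$,
\[
\|\widehat f\|_p\le|A|^\varepsilon\,\MM_C(A)^{1/2-1/p}\,\|f\|_2 .
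\]
In particular, $E(A)\le|A|^{2+4\varepsilon}\MM_{C(4,\varepsilon)}(A)$.
\end{theorem}
\begin{proof}
Fix an integer $k\ge2$ with $2k\ge p$, and set $\alpha:=\varepsilon/2$. Take the tuple from Lemma~\ref{lem:ext} and the exponent $\beta$ from Lemma~\ref{lem:split}. Take $\delta$ and $C_2$ from Lemma~\ref{lem:subspace}, and set $C:=C_2/\alpha$. We claim that
\begin{equation}\label{eq:hbound}
h\le\log\MM_C(A)+\varepsilon\log|A| .
\end{equation}
This is clear if $h=0$. Otherwise Lemma~\ref{lem:split} supplies Eq.~\eqref{eq:hyp}, so Lemma~\ref{lem:subspace} supplies $W$ and $V$.

Since $h\le\log|A|$, Markov's inequality shows that $|V|>|A|^C$ with probability at most $\alpha$. On the complementary event, the law of $X$ given $(\pi_VX,W)$ is supported on at most $\MM_C(A)$ points. Hence
\[
(1-\alpha)h\le\HH[X\mid\pi_VX,W]\le\log\MM_C(A)+\alpha\log|A| ,
\]
which gives Eq.~\eqref{eq:hbound}.

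Substituting Eq.~\eqref{eq:hbound} into Lemma~\ref{lem:ext} proves the estimate at the exponent $2k$. H\"older's inequality between the exponents $2$ and $2k$, together with Parseval's identity, proves it at $p$. For the energy bound, take $p=4$ and $f=1_A$.
\end{proof}

For large $p$ the subspace condition is also necessary. Let $\Lambda_p(A)$ be the maximum of $\|\widehat f\|_p/\|f\|_2$ over nonzero $f$ supported on $A$.

\begin{corollary}[Characterization by subspaces]\label{cor:char}
Suppose $A_1,A_2,\dots$ are subsets of finite binary vector spaces with $|A_l|\to\infty$. The following are equivalent.
\begin{enumerate}
\item For every fixed $p\ge2$, we have $\Lambda_p(A_l)=|A_l|^{o(1)}$.
\item For every fixed $C$, we have $\MM_C(A_l)=|A_l|^{o(1)}$.
\end{enumerate}
\end{corollary}
\begin{proof}
Theorem~\ref{thm:formal} shows that the second statement implies the first. Conversely, let $f$ be the indicator of a slice $A\cap(x+V)$ attaining $\MM_C(A)$. Then $|\widehat f|=\MM_C(A)$ on the annihilator of $V$, which has measure $1/|V|$. Hence
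\[
\MM_C(A)^{1/2}\le|A|^{C/p}\Lambda_p(A).
\]
Apply this to $A_l$, let $l\to\infty$, and then let $p\to\infty$.
\end{proof}

\section*{GenAI Usage Disclosure}

The arguments and the text of this paper were produced by a generative AI system.

\begin{thebibliography}{KYMP14}

\bibitem[CC09]{cce} E.~Carlen and D.~Cordero-Erausquin. Subadditivity of the entropy and its relation to Brascamp--Lieb type inequalities. \emph{Geom. Funct. Anal.}, 19, 2009.

\bibitem[CZ]{cz} Cohen and Zakharov. Preprint, Theorems~1.1 and~1.2, as quoted in \cite[Sections~1.1 and~9.4]{park}.

\bibitem[GGMT25]{ggmt} W.~T.~Gowers, B.~Green, F.~Manners, and T.~Tao. On a conjecture of Marton. \emph{Ann. of Math.}, 201(2):515--549, 2025.

\bibitem[KM24]{km} P.~Kothari and P.~Manohar. An exponential lower bound for linear 3-query locally correctable codes. In \emph{STOC}, 2024.

\bibitem[KRU11]{kru} S.~Kudekar, T.~Richardson, and R.~Urbanke. Threshold saturation via spatial coupling: why convolutional LDPC ensembles perform so well over the BEC. \emph{IEEE Trans. Inform. Theory}, 57, 2011.

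\bibitem[KYMP14]{kymp} S.~Kumar, A.~Young, N.~Macris, and H.~Pfister. Threshold saturation for spatially coupled LDPC and LDGM codes on BMS channels. \emph{IEEE Trans. Inform. Theory}, 60, 2014.

\bibitem[Lia24]{liao} J.-J.~Liao. Improved exponent for Marton's conjecture in $\F_2^n$. Preprint, 2024.

\bibitem[Par26]{park} J.~Park. Dimension-free exponential entropy quotients over $\F_2$. arXiv:2610.38525, 2026.

\bibitem[SY11]{shy} I.~Shkredov and S.~Yekhanin. Sets with large additive energy and symmetric sets. \emph{J. Combin. Theory Ser. A}, 118, 2011.

\bibitem[SY26]{sy} Z.~Song and S.~Yue. An improvement to the upper bound for Marton's covering conjecture. arXiv:2608.30336, 2026.

\bibitem[TV06]{tv} T.~Tao and V.~Vu. \emph{Additive Combinatorics}. Cambridge University Press, 2006.

\bibitem[YJNP14]{yjnp} A.~Yedla, Y.-Y.~Jian, P.~Nguyen, and H.~Pfister. A simple proof of Maxwell saturation for coupled scalar recursions. \emph{IEEE Trans. Inform. Theory}, 60, 2014.

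\end{thebibliography}

\appendix
\section{Arbitrary abelian groups}

This appendix replaces Sections~\ref{sec:pool} and~\ref{sec:growth} by a Fourier argument of the kind used for symmetric sets in~\cite{shy}. It does not use Marton's theorem.

A finite set $D\subseteq\Gamma$ is \emph{dissociated} if its subsets have distinct sums. Rudin's inequality~\cite[Section~4.5]{tv} states that $\|\widehat{1_D}\|_q\le C_0\sqrt{q|D|}$ for such a set and every $q\ge2$, where $C_0$ is absolute.

\begin{theorem}[General groups]\label{thm:general}
Suppose $2\le p<\infty$ and $\varepsilon\in(0,1]$. There is $C=C(p,\varepsilon)$ with the following property. Suppose $A$ is a finite nonempty subset of an abelian group, and set
\[
M:=\max\{|B|:\ B\subseteq A,\ \dim B\le|A|^\varepsilon\}.
\]
Then every $f$ supported on $A$ satisfies $\|\widehat f\|_p\le C|A|^\varepsilon M^{1/2-1/p}\|f\|_2$. In particular, $E(A)\le C^4|A|^{2+4\varepsilon}M$ with $C=C(4,\varepsilon)$.
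\end{theorem}
\begin{proof}
As before, it suffices to treat $p=2k$. By increasing $C$, we may assume that $|A|$ is large. Take the tuple from Lemma~\ref{lem:ext}, and apply Lemma~\ref{lem:split} with $\delta:=\varepsilon^2/2$. Let $\mu,\mu'$ be the laws of $Z,Z'$. Each has support of size at most $2^q$, where $q:=2+\delta^{-\beta}\log|A|$.

For $x$ in the support of $X$, let $\mu_x,\mu_x'$ be the laws of $Z,Z'$ given $X=x$. Set
\[
\varphi(x):=D_{\mathrm{KL}}(\mu_x\|\mu)+D_{\mathrm{KL}}(\mu_x'\|\mu').
\]
Then $\E\varphi(X)\le\delta\log|A|$. Let $B$ be the set of $x$ with $\varphi(x)\le\frac\varepsilon2\log|A|$. By Markov's inequality, $\Pr[X\notin B]\le\varepsilon$. Therefore
\begin{equation}\label{eq:hB}
h\le1+\log|B|+\varepsilon\log|A|
\end{equation}
whenever $B$ is nonempty, and $B$ is nonempty because the threshold is at least the mean of $\varphi(X)$.

Set $g:=\sqrt\mu$ and $g':=\sqrt{\mu'}$. Since $\mu_x'(x-z)=\mu_x(z)$, Jensen's inequality gives
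\[
(g*g')(x)\ge2^{-\varphi(x)/2}\ge|A|^{-\varepsilon/4}\qquad\text{for }x\in B.
\]
Suppose $D\subseteq B$ is dissociated, and define $u$ by $2/u+1/q=1$. We have
\[
|A|^{-\varepsilon/4}|D|\le\sum_{x\in D}(g*g')(x)\le\|\widehat g\|_u\,\|\widehat{g'}\|_u\,\|\widehat{1_D}\|_q\le2C_0\sqrt{q|D|}.
\]
The first step uses the preceding bound. The second step uses Parseval's identity and H\"older's inequality. The last step uses Rudin's inequality and the Hausdorff--Young bound $\|\widehat g\|_u\le|\operatorname{supp}g|^{1/(2q)}\|g\|_2\le\sqrt2$, together with the same bound for $g'$.

Thus $\dim B\le4C_0^2q|A|^{\varepsilon/2}\le|A|^\varepsilon$ for large $|A|$, and so $|B|\le M$. Substituting Eq.~\eqref{eq:hB} into Lemma~\ref{lem:ext} completes the proof.
\end{proof}

\end{document}
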